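\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=(\roman*)}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\J}{\mathbb J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{The Clemens--Griffiths criterion in every dimension}
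\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quantum connection splits $H^{n-1,1}$ of a rationally connected $n$-fold into constant subspaces. We show that a birational map either preserves such a subspace or identifies it with the whole space of top forms of an $(n-2)$-fold. Hence the integral lattice generated by $H^{n-1,1}$ of a rational $n$-fold is an orthogonal sum of transcendental lattices of $(n-2)$-folds. Applications include the irrationality of ample divisors in projective bundles over bases of any dimension and in products of projective spaces, under explicit numerical conditions, and the birational invariance of their lattices.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective rationally connected variety of dimension $n\geq3$. Integral cohomology is taken modulo torsion. If $U$ is a subspace of the middle complex cohomology of a smooth projective variety, let $\langle U\rangle$ be the smallest primitive integral Hodge substructure whose complexification contains $U$, with its intersection form. Put
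\[
\Lambda(X):=\langle H^{n-1,1}(X)\rangle,
\qquad
T(Z):=\langle H^{\dim Z,0}(Z)\rangle .
\]
Write $T(Z)(-1)$ for the Tate twist, with the sign of the form reversed. Blowing up a smooth $Z\subset X$ of codimension two adds the orthogonal summand $T(Z)(-1)$ to $\Lambda(X)$. Centers of higher codimension add nothing.

For $n=3$ the lattice $\Lambda(X)$ is $H^3(X,\Z)$. The criterion of Clemens--Griffiths \cite{CG} says that, for rational $X$, it is an orthogonal sum of lattices of curves. We study the following question.
\begin{quote}
\textbf{Question.} If $X$ is rational and $n$ is arbitrary, is $\Lambda(X)$ an orthogonal sum of lattices $T(Z)(-1)$ with $\dim Z=n-2$? Can the varieties $Z$ be detected on $X$, without any classification of $(n-2)$-folds?
\end{quote}

Weak factorization gives such a decomposition only after further summands $T(Z')(-1)$ are added to $\Lambda(X)$. For curves these cancel, because a Jacobian is indecomposable. Kulikov \cite{Kul} proposed to treat fourfolds by assuming the same indecomposability for surfaces, but it fails for the Fermat sextic \cite{ABB}.

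The Hodge atoms of Katzarkov--Kontsevich--Pantev--Yu \cite{KKPY}, which rest on Iritani's blowup theorem \cite{Iri23}, supply a cancellation principle with rational coefficients. For $n=4$, the integral statement follows from a preprint of OpenAI on cubic fourfolds and from Gu\'er\'e's derivation of its invariant from Iritani's theorem; see \cite{Gue}. Exponents of the quantum connection obstruct rationality in dimension at most four, by Carazolli--Cavenaghi--Katzarkov--Kontsevich--Martins \cite{CCKKM} and Cai--Harder--Lee \cite{CHL}. Both works use the classification of surfaces. For fivefolds, \cite{CKK} obtains a numerical obstruction from threefold centers that carry a top form.

We answer the Question in every dimension. The generalized eigenspaces of quantum multiplication by the Euler field on $H^{n-1,1}(X)$ do not depend on the quantum parameters (Proposition~\ref{prop:blocks}). We call them the \emph{blocks} of $X$. Theorem~\ref{thm:criterion} shows that a birational map treats each block $U$ in one of two ways. Either it carries $U$ onto a block of the target, or it contracts a divisor birational to $Z\times\PP^1$ whose Abel--Jacobi map is an isometry $\langle U\rangle\cong T(Z)(-1)$. If $X$ is rational, or only ruled, we deduce (Corollary~\ref{cor:rational}) that
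\begin{equation}\label{eq:intro}
\Lambda(X)\cong T(Z_1)(-1)\perp\cdots\perp T(Z_k)(-1),
\end{equation}
with one summand for each block. Moreover, at the eigenvalue $\lambda$ of each block, the quantum connection on Hodge classes then has a formal solution
\begin{equation}\label{eq:intro-solution}
e^{\lambda/u}\,u^{1-n/2}(v_0+v_1u+\cdots),\qquad v_0\neq0 .
\end{equation}
No cyclicity or exponential type hypothesis is needed. As in \cite{Gue}, integrality comes from the leading term of Iritani's isomorphism. The constancy of the blocks makes it unnecessary to know the rest of that isomorphism.

\medskip

Section~\ref{sec:applications} applies the criterion to a smooth ample divisor $X\in|L|$ on a variety $M$. Suppose that $K_M+aL$ is nef for a rational number $a>1$. Under an invertibility hypothesis, the powers of $u$ that can occur in \eqref{eq:intro-solution} lie in a set determined by $a$ and the degrees of $K_M+aL$ (Theorem~\ref{thm:exponents}). This gives an irrationality criterion in which no quantum matrix of $X$ is computed (Theorem~\ref{thm:divisor}).

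The criterion covers fibrations in hypersurfaces of degree $d$ and index $r<d$ with $r\nmid d$, over rationally connected bases of any dimension, under an explicit twisting condition (Example~\ref{ex:bundles}). It also shows that every smooth divisor of multidegree $(3,\dots,3)$ in $(\PP^4)^k$ is irrational, for every $k$ (Example~\ref{ex:products}). These are Fano varieties of index two, and $k=1$ is the cubic threefold. In all these examples the integral lattice $\Lambda(X)$ is a birational invariant within the class. In odd dimension the results hold for every smooth member. Specialization methods \cite{Kol,BBPZ} treat very general members.

\medskip

The number $n+2-2a$ extends the Serre dimension $\sigma$ of \cite{KP} that appears in the question of \cite{CCKKM}. We therefore expect $X$ to be irrational whenever $n\geq3$ and $K_M+2L$ is big. We do not prove this. The decomposition \eqref{eq:intro} is unconditional, but Theorem~\ref{thm:divisor} excludes certain resonant values of $a$, including those of fibers of index one. In even dimension it also excludes members with additional Hodge classes.

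\section{Basics on the quantum connection}

All varieties are complex, smooth, projective and connected unless they are introduced as divisors.

\subsection{The connection over the Hodge locus}

Let $W$ have dimension $k$. Let $H_{\Hdg}(W)$ be the complex span of its rational Hodge classes, with a homogeneous basis $T_0=\mathbf1,T_1,\dots$. Write $|T|$ for half the cohomological degree of $T$. Put
\[
\tau=\sum_i\tau_iT_i,\qquad \epsilon=\sum_i(1-|T_i|)\tau_iT_i .
\]
Give $\tau_i$ the degree $1-|T_i|$. For an effective class $\beta\in H_2(W,\Z)/\text{torsion}$, give $Q^\beta$ the degree $c_1(W)\cdot\beta$. Let $R_W$ be the ring of finite sums of homogeneous formal series in $Q$ and $\tau$. It is a domain.

The big quantum product $\star$ at $\tau$ is defined on $H^*(W,\C)\otimes R_W$. With $u$ of degree one, the quantum connection is
\[
\nabla_{\partial_u}=\partial_u+\frac{K}{u^2}+\frac Gu,
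\qquad
\nabla_\xi=\xi+\frac{C_\xi}{u}.
\]
Here $K=-(c_1(W)+\epsilon)\star$, and $G$ acts on $H^i(W)$ by $(i-k)/2$. The derivation $\xi$ is either $\partial_{\tau_i}$, with $C_\xi=T_i\star$, or $Q^\beta\mapsto(D\cdot\beta)Q^\beta$ for a divisor class $D$, with $C_\xi=D\star$. Flatness gives
\begin{equation}\label{eq:flat}
[K,C_\xi]=0,\qquad \xi(K)=-C_\xi+[G,C_\xi].
\end{equation}
The operator $K$ is self-adjoint and $G$ is skew-adjoint for the Poincar\'e pairing $g$. Gromov--Witten classes are algebraic. Hence $K$ and $C_\xi$ preserve $H_{\Hdg}(W)$ and each of the spaces
\[
H^{(w)}(W):=\bigoplus_{p-q=w}H^{p,q}(W).
\]

\begin{lemma}\label{lem:constants}
An element of $\overline{\Frac R_W}$ killed by all the derivations $\xi$ lies in $\C$.
\end{lemma}
\begin{proof}
The coefficients of its minimal polynomial are also killed, so it suffices to treat a quotient $f/h$ with $f,h\in R_W$. Order the monomials by a generic positive linear form in their exponents. Suppose $f\neq0$, and compare lowest terms in $h\,\xi(f)=f\,\xi(h)$ for the Novikov derivations and for $\tau_i\partial_{\tau_i}$. We find that $f$ and $h$ have the same lowest monomial. Choose $c\in\C$ so that this monomial cancels in $f-ch$. The same argument then gives $f-ch=0$.
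\end{proof}

\subsection{Leading powers}

\begin{definition}
Let $F\supset\C$ be a field, let $V$ be a finite-dimensional $F$-vector space, and let $K,G\in\operatorname{End}V$. A number $s\in\Q$ is a \emph{leading power at $\lambda\in F$} if $\partial_u+K/u^2+G/u$ has a formal horizontal section
\[
e^{\lambda/u}u^s\sum_{i\geq0}v_iu^i,\qquad v_i\in V,\quad v_0\neq0 .
\]
For a variety $W$ we always take $F=\Frac R_W$ and $V=H_{\Hdg}(W)\otimes F$.
\end{definition}

These are the log-free solutions of \cite[\S5]{CCKKM}, but we do not reduce $s$ modulo $\Z$. Horizontality is the linear system
\begin{equation}\label{eq:recursion}
(\lambda-K)v_0=0,\qquad(\lambda-K)v_i=(G+s+i-1)v_{i-1}\quad(i\geq1).
\end{equation}
Leading powers are preserved by isomorphisms of connections that are invertible over $F[[u]]$. They are also unchanged by extension of $F$. Indeed, a solution over a larger field descends when we apply to its coefficients an $F$-linear functional that does not kill $v_0$.

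\section{The blocks of $H^{n-1,1}$}

\subsection{Constancy of the spectral decomposition}

Let $X$ be rationally connected of dimension $n\geq3$. Then $H^{n-2,0}(X)=0$, and $H^{n,2}(X)=0$ by duality. Thus
\begin{equation}\label{eq:middle}
H^{(n-2)}(X)=H^{n-1,1}(X).
\end{equation}
This space is preserved by $K$ and the $C_\xi$, and $G$ vanishes on it.

\begin{proposition}\label{prop:blocks}
There is a decomposition $H^{n-1,1}(X)=\bigoplus U$ into complex subspaces whose scalar extensions are the generalized eigenspaces of $K$ over $\overline{\Frac R_X}$. The eigenvalue $\lambda_U$ on $U$ lies in $R_X$ and is homogeneous of degree one.
\end{proposition}
\begin{proof}
Restrict all operators to $H^{n-1,1}(X)$. By \eqref{eq:flat}, $\xi(K)=-C_\xi$ commutes with $K$. Let $\Pi$ be a spectral projector of $K$. It is a polynomial in $K$, so it commutes with $\xi(K)$. Differentiating $[K,\Pi]=0$ now gives $[K,\xi(\Pi)]=0$, and hence $[\Pi,\xi(\Pi)]=0$.

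Differentiating $\Pi^2=\Pi$ then gives $(1-2\Pi)\xi(\Pi)=0$. Thus $\xi(\Pi)=0$, and $\Pi$ has complex entries by Lemma~\ref{lem:constants}. The eigenvalue is $\tr(K\Pi)/\rk\Pi$. The entries of $K$ on a single cohomological degree are homogeneous of degree one.
\end{proof}

We call the subspaces $U$ the \emph{blocks} of $X$.

\subsection{Varieties with a top form}

The next statement is all that we use about blowup centers.

\begin{proposition}\label{prop:top}
Let $Z$ have dimension $k\geq1$ and $H^{k,0}(Z)\neq0$. Then $K$ acts by the scalar $-\tau_0$ on $H^{k,0}(Z)$ and on the point class $[\mathrm{pt}]$. In particular,
\[
e^{-\tau_0/u}u^{-k/2}[\mathrm{pt}]
\]
is horizontal for $\nabla_{\partial_u}$ at every value of the parameters.
\end{proposition}
\begin{proof}
The variety $Z$ is not uniruled. So for $\beta\neq0$ no evaluation map $\overline{\mathcal M}_{0,r}(Z,\beta)\to Z$ is surjective. The virtual class is a rational combination of pushforwards of fundamental classes of smooth projective varieties. On each of these, the pullbacks of $[\mathrm{pt}]$ and of a holomorphic $k$-form vanish.

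Quantum multiplication on these classes is therefore cup product. Their cup product with a Hodge class of positive degree is zero by type. Finally, $G[\mathrm{pt}]=\frac k2[\mathrm{pt}]$.
\end{proof}

\section{Blowups and the rationality criterion}

Let $\varphi\colon\widetilde X\to X$ be the blowup along a connected smooth center $Z$ of codimension $c\geq2$. Write $j\colon E\hookrightarrow\widetilde X$ and $\pi\colon E\to Z$ for the exceptional divisor. Let $q$ have degree $c-1$. Let $R$ be the graded completion of $\C[q^{\pm1/(2c-2)}][Q,\widetilde\tau]$, where $Q$ is the Novikov variable of $X$ and $\widetilde\tau$ is the Hodge parameter of $\widetilde X$. The domain $R$ contains $R_{\widetilde X}$ through $\widetilde Q^\beta=Q^{\varphi_*\beta}q^{-E\cdot\beta}$.

We use Iritani's theorem in the following form. For its compatibility with Hodge structures, see \cite[\S5]{KKPY} and \cite[\S\S1--2]{Gue}.

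\begin{theorem}[{\cite[Thms.~1.1 and 5.18]{Iri23}}]\label{thm:iritani}
There are an invertible homogeneous formal change of Hodge parameters $\widetilde\tau\mapsto(\tau,\varsigma_1,\dots,\varsigma_{c-1})$ and an isomorphism
\[
\Psi\colon H^*(\widetilde X)\otimes R[[u]]\longrightarrow
\bigl(H^*(X)\oplus H^*(Z)^{\oplus(c-1)}\bigr)\otimes R[[u]]
\]
with the following properties.
\begin{enumerate}
\item $\Psi$ identifies the quantum connection of $\widetilde X$ with the sum of those of $X$ at $\tau$ and of $Z$ at the $\varsigma_i$.
\item $\Psi$ preserves $H_{\Hdg}$ and each $H^{(w)}$.
\item $\Psi$ is homogeneous. Its component $\Psi_X$ preserves degrees, and its other components lower the cohomological degree by $c$.
\item At $Q=\widetilde\tau=0$, the expressions $\tau$, $\Psi(\varphi^*\alpha)-(\alpha,0)$ and $\Psi_X(j_*\pi^*\gamma)$ involve only negative powers of $q$, for $\alpha\in H^*(X)$ and $\gamma\in H^*(Z)$.
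\end{enumerate}
\end{theorem}

The resulting map $R_X\to R$ is injective. To see this, let $\tau^\circ$ be the value of $\tau$ at $Q=\widetilde\tau=0$, and take $\tau'=\tau-\tau^\circ$ as part of a coordinate system. By (iv), the coefficient of $q^0$ in $f(Q,\tau'+\tau^\circ)$ is $f(Q,\tau')$.

\begin{proposition}\label{prop:blowup}
Let $X$ be rationally connected of dimension $n\geq3$.
\begin{enumerate}
\item The blocks of $\widetilde X$ are the spaces $\varphi^*U$, for $U$ a block of $X$, together with $U_E:=j_*\pi^*H^{n-2,0}(Z)$ when this space is nonzero.
\item The leading powers of $\widetilde X$ at $\lambda_{\varphi^*U}$ are those of $X$ at $\lambda_U$.
\item If $U_E\neq0$, then $1-n/2$ is a leading power of $\widetilde X$ at $\lambda_{U_E}$.
\end{enumerate}
\end{proposition}
\begin{proof}
We have $H^{(n-2)}(Z)=H^{n-2,0}(Z)$, which is zero unless $c=2$. By \eqref{eq:middle}, the value of $\Psi$ at $u=0$ restricts to an isomorphism
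\[
\Psi_0\colon H^{n-1,1}(\widetilde X)\otimes R\longrightarrow
\bigl(H^{n-1,1}(X)\oplus H^{n-2,0}(Z)\bigr)\otimes R
\]
that intertwines the operators $K$.

We first check that $\lambda_U(\tau)$ is not an eigenvalue on any copy of $H^*(Z)$. On the $i$th copy, $K$ is $-\varsigma_{i,0}$ plus an operator independent of the unit coordinate $\varsigma_{i,0}$. The function $\lambda_U(\tau)$ is also independent of this coordinate. So $\det(\lambda_U(\tau)-K)$ is a monic polynomial in $\varsigma_{i,0}$, and is nonzero.

By Proposition~\ref{prop:top} and the injectivity of $R_X\to R$, the generalized eigenspaces on the right are therefore the blocks of $X$ and the whole of $H^{n-2,0}(Z)$. Hence, for each block $\widetilde U$ of $\widetilde X$, one of these constant subspaces $U'$ satisfies
\begin{equation}\label{eq:constant}
\Psi_0(\widetilde U)\subset U'\otimes R,\qquad\dim U'=\dim\widetilde U .
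\end{equation}

Let $\Psi^\circ$ be the value of $\Psi_0$ at $Q=\widetilde\tau=0$. Its entries have degree zero by Theorem~\ref{thm:iritani}(iii), so they do not involve $q$. By Theorem~\ref{thm:iritani}(iv), it sends $\varphi^*\alpha$ to $(\alpha,0)$ and $U_E$ into $H^{n-2,0}(Z)$. It is invertible. Since $\widetilde U$ and $U'$ are constant, we may specialize \eqref{eq:constant}, and we obtain $\Psi^\circ(\widetilde U)=U'$. This proves (i), and identifies the corresponding eigenvalues in $R$.

Leading powers may be computed over $\Frac R$, on the right side of $\Psi$. A solution at $\lambda_U(\tau)$ has no component in the copies of $H^*(Z)$, by \eqref{eq:recursion} and the disjointness just shown. This proves (ii). The solution of Proposition~\ref{prop:top}, with $k=n-2$, proves (iii).
\end{proof}

\begin{theorem}\label{thm:criterion}
Let $\phi\colon X\dashrightarrow X'$ be a birational map of rationally connected varieties of dimension $n\geq3$, and let $U$ be a block of $X$. Then one of the following holds.
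\begin{enumerate}
\item There is a block $U'$ of $X'$ whose pullback to a common resolution equals that of $U$. The graph of $\phi$ induces a Hodge isometry $\langle U\rangle\cong\langle U'\rangle$.
\item The map $\phi$ contracts a prime divisor $D\subset X$ with the following property. There are a resolution $f\colon\widetilde D\to D$, a variety $Z$ of dimension $n-2$, and a morphism $h\colon\widetilde D\to Z$ birational to the projection $Z\times\PP^1\to Z$, such that
\[
h_*f^*\colon\langle U\rangle\longrightarrow T(Z)(-1)
\]
is a Hodge isometry carrying $U$ onto $H^{n-2,0}(Z)$. Moreover, $1-n/2$ is a leading power of $X$ at $\lambda_U$.
\end{enumerate}
\end{theorem}
\begin{proof}
By \cite[Thm.~0.1.1]{AKMW}, $\phi$ factors through smooth projective varieties $X=X_0,\dots,X_l=X'$, each step being a blowup or blowdown with connected smooth center. There is also an index $i_0$ such that $X_i\to X$ is a morphism for $i\leq i_0$ and $X_i\to X'$ is a morphism for $i\geq i_0$. Choose a common resolution $p_i\colon W\to X_i$. Pullback by a birational morphism is an isometric embedding split by pushforward, so it commutes with $\langle-\rangle$.

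Starting from $U_0=U$, use Proposition~\ref{prop:blowup}(i) to define blocks $U_i$ of $X_i$ with $p_i^*U_i=p_0^*U$. If we reach $X_l$, then (i) holds.

Otherwise we stop at an index $i$ where $X_i$ is the blowup of $X_{i+1}$ along some $Z$ and $U_i=U_E$. We have $i\geq i_0$, since for $i<i_0$ the block $U_i$ is pulled back from $X$ through $X_{i+1}$. So $E$ is contracted in $X'$. The statement on leading powers follows from Proposition~\ref{prop:blowup}(ii) and (iii).

By the classical blowup formula, $j_*\pi^*$ is a Hodge isometry from $T(Z)(-1)$ onto $\langle U_E\rangle$. So each $x\in\langle U\rangle$ satisfies $p_0^*x=p_i^*j_*\pi^*y$ for a unique $y\in T(Z)$, and $x\mapsto y$ is a Hodge isometry onto $T(Z)(-1)$.

Let $\widetilde D$ resolve the strict transform of $E$ in $W$, with its maps $f$ to $X$ and $h$ to $Z$. Then
\[
h_*f^*x=\pi_*j^*j_*\pi^*y=-y .
\]
In particular $f^*$ is nonzero on $H^{n-1,1}(X)$, so $D=f(\widetilde D)$ has dimension $n-1$. Since $p_0$ is birational, so is $f\colon\widetilde D\to D$. This proves (ii).
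\end{proof}

We call $X$ \emph{ruled} if it is birational to a product $B\times\PP^1$. Rational varieties are ruled.

\begin{corollary}\label{cor:rational}
Let $X$ be rationally connected and ruled, of dimension $n\geq3$, with blocks $U_1,\dots,U_k$. Then
\begin{equation}\label{eq:split}
\Lambda(X)=\langle U_1\rangle\perp\cdots\perp\langle U_k\rangle
\end{equation}
over $\Z$, and every $U_i$ satisfies Theorem~\ref{thm:criterion}(ii). In particular, \eqref{eq:intro} holds with $p_g(Z_i)=\dim U_i$, and $1-n/2$ is a leading power at every $\lambda_{U_i}$.
\end{corollary}
\begin{proof}
Let $X$ be birational to $X'=B\times\PP^1$. The variety $B$ is rationally connected of dimension $n-1$, so $H^{n-1,1}(X')=H^{n-1,1}(B)\oplus H^{n-2,0}(B)=0$. Thus $X'$ has no blocks, and Theorem~\ref{thm:criterion}(i) cannot occur.

For a blowup we have $\Lambda(\widetilde X)=\varphi^*\Lambda(X)\perp\langle U_E\rangle$. By Proposition~\ref{prop:blowup}(i), the equality \eqref{eq:split} holds for $\widetilde X$ if and only if it holds for $X$. It holds trivially for $X'$, and weak factorization finishes the proof.
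\end{proof}

\section{Applications}\label{sec:applications}

Throughout this section, $M$ has dimension $n+1\geq4$, the line bundle $L$ is ample and globally generated, and $X\in|L|$ is smooth and rationally connected.

\subsection{Hyperplane sections}

Monodromy forces the sum \eqref{eq:intro} to have a single term. It is used in a similar way for fourfolds in \cite{BFGMP}.

\begin{proposition}
Suppose that $L$ is very ample and $h^{n-1,1}(M)=0<h^{n-1,1}(X)$. If $X$ is ruled, then $\Lambda(X)\cong T(Z)(-1)$ for a single $(n-2)$-fold $Z$, and $p_g(Z)=h^{n-1,1}(X)$.
\end{proposition}
\begin{proof}
The vanishing cohomology $V\subset H^n(X,\C)$ contains $H^{n-1,1}(X)$ and is an irreducible monodromy representation. The monodromy group is infinite, since otherwise the Hodge filtration would be constant and $V$ would have a single Hodge type. By \cite[\S4.4]{Del}, its Zariski closure is the full isometry group of $V$.

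Let $V'\subset V$ be the orthogonal complement of the Hodge classes. Its isometry group fixes $H_{\Hdg}(X)$ and the curve classes. It preserves Gromov--Witten invariants, by deformation invariance. So it commutes with $K$, and $K$ is scalar on $V'$. Hence $X$ has one block.
\end{proof}

\subsection{Irrational ample divisors}

Fix a rational number $a>1$ such that
\[
P:=K_M+aL
\]
is nef. Call an effective class $\beta$ \emph{vertical} if $P\cdot\beta=0$. Let $\star_{\mathrm v}$ be the small quantum product of $M$ in which only vertical classes are kept. Let $\Gamma$ be the monoid, including zero, generated by the classes of rational curves in $M$. We consider three conditions.
\begin{itemize}
\item[(H)] The restriction $H_{\Hdg}(M)\to H_{\Hdg}(X)$ is surjective.
\item[(I)] The operator $L\star_{\mathrm v}$ on $H_{\Hdg}(M)$ has nonzero determinant.
\item[(N)] $j(a-1)+P\cdot\beta\neq1$ for all integers $j\geq1$ and all $\beta\in\Gamma$.
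\end{itemize}
By the Lefschetz theorems, (H) holds whenever $n$ is odd. For even $n$, it holds for very general $X$ if $L$ is very ample and $h^{n-1,1}(X)>h^{n-1,1}(M)$, by the Noether--Lefschetz theorem.

\begin{theorem}\label{thm:divisor}
Assume \textup{(H), (I), (N)} and $h^{n-1,1}(X)\neq0$. Then $X$ is not ruled, and hence is irrational. Every birational map $X\dashrightarrow X'$ embeds $\Lambda(X)$ primitively and isometrically in $\Lambda(X')$. If $X'$ satisfies the same hypotheses, this embedding is an isomorphism of integral Hodge structures.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:exponents}, every leading power $s$ at the eigenvalue of a block satisfies
\[
s+\frac n2=j(a-1)+P\cdot\beta+k,\qquad j\geq1,\quad\beta\in\Gamma,\quad k\in\Z_{\geq0}.
\]
The value $s=1-n/2$ would force $k=0$ and contradict (N). So Theorem~\ref{thm:criterion}(ii) never occurs, and $X$ is not ruled by Corollary~\ref{cor:rational}.

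Every block therefore satisfies Theorem~\ref{thm:criterion}(i). On a common resolution, the pullback of $H^{n-1,1}(X)$ lies in that of $H^{n-1,1}(X')$. Applying $\langle-\rangle$ gives the remaining assertions.
\end{proof}

\begin{example}[Projective bundles]\label{ex:bundles}
Let $p\colon M\to B$ be the projectivization of a vector bundle of rank $N$ over a rationally connected variety. Let $L$ have degree $d$ on the fibers, and put $r=N-d$ and $a=N/d$. Assume that $0<r<d$ and $r\nmid d$. Then $P=p^*\Delta$ for a $\Q$-divisor $\Delta$ on $B$. Suppose that
\begin{enumerate}
\item $\Delta$ is nef, and $\Delta\cdot C>2-a$ for every rational curve $C\subset B$;
\item $H^0(M,K_M+2L)\neq0$.
\end{enumerate}
We check the hypotheses of Theorem~\ref{thm:divisor}.

The general fiber $Y$ of $X\to B$ is a Fano hypersurface, so $X$ is rationally connected \cite{GHS}. Condition (N) follows from (i) and $a-1=r/d$. The vertical rational curves lie in the fibers of $p$. Hence $L\star_{\mathrm v}$ is linear over $H^*(B)$. Modulo the nilpotent ideal $H^{>0}(B)$, it is $d$ times quantum multiplication by the hyperplane class of $\PP^{N-1}$. This gives (I).

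Finally, consider the exact sequence
\[
0\longrightarrow\Omega_X^{n-1}\longrightarrow T_M|_X\otimes K_X\longrightarrow\cO_X(K_M+2L)\longrightarrow0 .
\]
On $Y$, the middle term is an extension of copies of $\cO_Y(-r)$ by $T_{\PP^{N-1}}(-r)|_Y$. It has no sections, since $r\geq2$ and $\dim Y\geq3$. Also $H^0(M,K_M+L)=0$. Thus $H^0(M,K_M+2L)$ injects into $H^{n-1,1}(X)$.

Therefore every smooth $X\in|L|$ is irrational if $n$ is odd. If $n$ is even, the same holds for those satisfying (H). For fibrations in cubic threefolds, the inequality in (i) reads $\Delta\cdot C>1/3$.
\end{example}

\begin{example}[Products of projective spaces]\label{ex:products}
Let $X\subset\prod_i\PP^{N_i-1}$ have multidegree $(d_i)$, with all $d_i\geq1$. Put $a=\max_iN_i/d_i$ and assume $1<a<2$. Then $P$ is nef. The eigenvalues of $L\star_{\mathrm v}$ are the sums $\sum d_iq_i^{1/N_i}$ over the indices with $N_i=ad_i$, for all choices of roots. They are nonzero, so (I) holds. Condition (N) becomes
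\[
1\notin(a-1)\Z_{>0}+\sum_i(ad_i-N_i)\Z_{\geq0}.
\]
Assume this, and project away from a factor with $N_i=ad_i$. The argument of Example~\ref{ex:bundles} shows that $X$ is rationally connected and that $h^{n-1,1}(X)\neq0$. So Theorem~\ref{thm:divisor} applies under (H). It applies, for instance, to every smooth divisor
\begin{enumerate}
\item of multidegree $(3,\dots,3)$ in $(\PP^4)^k$, for $k\geq1$;
\item of bidegree $(e,3)$ in $\PP^b\times\PP^4$, for $b$ even and $5e\geq3b+5$.
\end{enumerate}

Condition (N) cannot simply be dropped from Theorem~\ref{thm:divisor}. A smooth divisor of bidegree $(1,d)$ in $\PP^1\times\PP^n$, with $2d>n+1$, is rational and has $h^{n-1,1}\neq0$. It satisfies (I) with $a=2$.
\end{example}

\appendix

\section{Leading powers of an ample divisor}

We keep the notation of Section~\ref{sec:applications}. Put
\[
\Sigma:=\Z_{\geq0}+(a-1)\Z_{\geq0}+P\cdot\Gamma .
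\]
This is a discrete submonoid of $\Q_{\geq0}$.

\begin{theorem}\label{thm:exponents}
Assume \textup{(H)}, \textup{(I)} and $1/(a-1)\notin\Z$. Let $\lambda\in R_X$ be homogeneous of degree one. Then every leading power $s$ of $X$ at $\lambda$ satisfies
\[
s+\frac n2\in(a-1)+\Sigma .
\]
\end{theorem}

For the cubic threefold, the two smallest values allowed are $-5/6$ and $-1/6$. These are the powers computed in \cite{CCKKM}. The proof is a formal version of the Laplace transform in the quantum Lefschetz theorem of Coates--Givental \cite{CoG}.

\begin{proof}
We first express the connection of $X$ through the quantum product of $M$. We then locate $\lambda$, bound the growth of a solution, and read off $s$.

\medskip
\noindent\emph{Quantum Lefschetz.}
From now on, $\tau$, $\epsilon$ and $\star$ refer to $M$, while $K$, $G$ and $\nabla$ refer to $X$. Let $\iota\colon X\hookrightarrow M$ be the inclusion. Define $S$ like $R_M$, but with $\deg Q^\beta=-(K_M+L)\cdot\beta$, and put $F=\Frac S$.

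For a variety $W$, let $\J^W=\sum_\beta Q^\beta\J^W_\beta$ be the inverse of the standard fundamental solution, so that $\J^W(\mathbf1)$ is the $J$-function. It transforms $\nabla_{\partial_{\tau_i}}$ into $\partial_{\tau_i}$, and $u\nabla_{\partial_u}$ into $u\partial_u-c_1(W)/u+G$. For homogeneous $T\in H_{\Hdg}(M)$ and $j\geq0$, set
\[
I_{j,T}:=\iota^*\sum_\beta Q^\beta\,\J^M_\beta(T)\prod_{k=1}^{L\cdot\beta+j}(L+ku).
\]
The quantum Lefschetz theorem \cite{CoG}, see also \cite[\S2]{Iri11}, states that $I_{0,\mathbf1}=\J^X(e_{0,\mathbf1})$. Here $\J^X$ is evaluated at a point $\varsigma\equiv\iota^*\tau\pmod Q$, and $e_{0,\mathbf1}$ involves only nonnegative powers of $u$. Both $\varsigma$ and $e_{0,\mathbf1}$ are determined recursively by this equation. They are therefore homogeneous and have coefficients in $H_{\Hdg}(X)$.

By (H) and the Lefschetz theorem for $H_2$, pullback along $\varsigma$ is an injection $R_X\to S$. We may thus work with the pulled-back connection on $\cH:=H_{\Hdg}(X)\otimes F[[u]]$.

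Write $\partial_T$ for the derivative of $\tau$ in the direction $T$. We have $I_{0,T}=u\partial_TI_{0,\mathbf1}$, and the divisor equation gives $I_{j+1,T}=(u\partial_L+(j+1)u)I_{j,T}$. Hence $I_{j,T}=\J^X(e_{j,T})$, where
\begin{equation}\label{eq:e}
e_{0,T}=u\nabla_{\partial_T}e_{0,\mathbf1},
\qquad
e_{j+1,T}=\bigl(u\nabla_{\partial_L}+(j+1)u\bigr)e_{j,T}.
\end{equation}
Since $e_{0,T}\equiv\iota^*T\pmod Q$, the sections $e_{0,T}$ span $\cH$.

Introduce a variable $t$, and write $e(t^jT):=e_{j,T}$. Let $\star_t$ be obtained from $\star$ by replacing $Q^\beta$ with $t^{L\cdot\beta}Q^\beta$. The equation $u\partial_{T'}\J^M(T)=\J^M(T'\star T)$ gives
\[
u\nabla_{\partial_{T'}}e(t^jT)=e(t^j\,T'\star_tT).
\]
Taking $T'=L$ and using \eqref{eq:e}, we obtain
\begin{equation}\label{eq:R1}
e(t^j\,L\star_tT)=e\bigl((t-(j+1)u)\,t^jT\bigr).
\end{equation}
The series $I_{j,T}$ is homogeneous of degree $j+|T|$, and $c_1(X)$ is the restriction of $(a-1)L-P$. Euler's identity and the divisor equation give
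\[
u\nabla_{\partial_u}e_{j,T}
=\Bigl(j+|T|-\frac n2-\nabla_{\partial_{(a-1)L-P+\epsilon}}\Bigr)e_{j,T}.
\]
Use \eqref{eq:e} for the term in $L$, and put $s_0:=a-1-n/2$. This becomes
\begin{equation}\label{eq:R2}
u\nabla_{\partial_u}e(t^jT)
=e\Bigl((aj+|T|+s_0)\,t^jT+u^{-1}t^j\bigl(P-\epsilon-(a-1)t\bigr)\star_tT\Bigr).
\end{equation}

Give the monomial $u^it^jT$ the \emph{weight} $i+aj+|T|$, and give $F$ weight zero. By the dimension axiom, the term of $T'\star_t$ with coefficient $Q^\beta\prod_i\tau_i^{\nu_i}$ raises weight by
\begin{equation}\label{eq:weight}
|T'|+P\cdot\beta+\sum_i\nu_i(|T_i|-1).
\end{equation}
Only $\beta\in\Gamma$ and $\nu_0=0$ occur, so this number lies in $|T'|+\Sigma$.

Write $L\star_t=A+A'$, where $A$ raises weight by exactly one and the terms of $A'$ raise it by more. At $\tau=0$ and $t=1$, the operator $A$ is $L\star_{\mathrm v}$. Let $\rho=\dim H_{\Hdg}(M)$. By (I), the number $j_0:=\rho/a$ is an integer, and
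\begin{equation}\label{eq:det}
\det A=\delta\,t^{j_0},
\qquad
\det(L\star_t-t)=t^{j_0}\bigl(\delta+O(t)\bigr).
\end{equation}
Here $\delta$ involves only vertical classes, and $\delta|_{\tau=0}\neq0$.

\medskip
\noindent\emph{The eigenvalue.}
Let $e^{\lambda/u}u^sv(u)$ be horizontal, with $v(0)\neq0$. Let $C$ be the reduction of $u\nabla_{\partial_L}$ modulo $u$. It commutes with $K$. Let $\Pi$ be a joint spectral projector of $(K,C)$, with eigenvalues $(\lambda,t_0)$. Since $\partial_L\Pi$ is off-diagonal with respect to $\Pi$, equation \eqref{eq:flat} gives
\[
\partial_L\tr(K\Pi)=\tr\bigl(\partial_L(K)\Pi\bigr)=-\tr(C\Pi).
\]
Thus $C$ has the single eigenvalue $t_0=-\partial_L\lambda\in S$ on the generalized $\lambda$-eigenspace of $K$. It is homogeneous of degree one.

Choose a nonzero common eigencovector $\ell$ for $(\lambda,t_0)$, with entries in $S$. Put $\eta(T):=\ell(e_{0,T}|_{u=0})$. Then $\eta\neq0$, and $\ell(e_{j,T}|_{u=0})=t_0^j\,\eta(T)$ by \eqref{eq:e}. Equation \eqref{eq:R1} now gives $\det(L\star_{t_0}-t_0)=0$.

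Suppose $t_0\neq0$. Then $\delta+O(t_0)=0$ by \eqref{eq:det}. Set $\tau$ and all nonvertical $Q^\beta$ to zero. This is a ring homomorphism because $P$ is nef. It kills $t_0$, because a vertical class of degree one would satisfy $(a-1)L\cdot\beta=1$. It does not kill $\delta$, a contradiction. Hence $t_0=0$.

At $t=0$ the product $\star_t$ is cup product. The polar part of \eqref{eq:R2} therefore gives $\lambda\,\eta(T)=\eta((P-\epsilon)\cup T)$. Thus $\lambda=-\tau_0$.

\medskip
\noindent\emph{Growth of the solution.}
Define $f(x):=g(v(-u),x)$ for $x\in\cH[u^{-1}]$. The adjointness properties of $K$ and $G$ give
\begin{equation}\label{eq:f}
f\bigl((u\nabla_{\partial_u}-\lambda/u)x\bigr)=(u\partial_u+s)f(x).
\end{equation}
The generalized eigenspace decomposition of $K$ lifts to a decomposition $\cH=\cH_\lambda\oplus\cH'$ preserved by the connection in all directions; see \cite[\S2.2]{CHL}. The functional $f$ vanishes on $\cH'$. Otherwise, by \eqref{eq:f}, its lowest coefficient would be a nonzero covector on $\cH'/u\cH'$ killed by $K-\lambda$.

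On $\cH_\lambda$, each operator $u\nabla_{\partial_L}+ju$ commutes with $u$ and reduces modulo $u$ to the nilpotent operator $C$. So \eqref{eq:e} gives $\ord_uf(e_{j,T})\to\infty$ as $j\to\infty$. Hence $\Phi:=f\circ e$ extends continuously to $H_{\Hdg}(M)\otimes F[[t,u]][u^{-1}]$.

We may apply $f$ term by term to \eqref{eq:R1} and \eqref{eq:R2}. Indeed, each coefficient of $f$ becomes $Q$-adically continuous after clearing a denominator, and only finitely many effective classes have a given $L$-degree.

Let $m(w)$ be the least value of $\ord_u\Phi(t^jT)$ over the monomials $t^jT$ of weight at least $w$. We claim that $m(w)\geq1+m(w-1)$ for large $w$. We may assume that $m(w)$ is finite. Among the monomials attaining it, choose one, $t^jT$, of greatest weight.

For large $w$ we have $j\geq j_0$. By \eqref{eq:det}, $t^jT=Ax$ for some $x\in H_{\Hdg}(M)\otimes F[t]$ whose weight is one less. Equation \eqref{eq:R1} gives
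\[
\Phi(t^jT)=\Phi\bigl((t-A')x\bigr)-u\,\Phi\bigl((t\partial_t+1)x\bigr).
\]
Since $a>1$, all terms of $(t-A')x$ have greater weight than $t^jT$. The first term on the right therefore has order greater than $m(w)$. The second has order at least $1+m(w-1)$. This proves the claim. Consequently there is a constant $c$ such that
\begin{equation}\label{eq:growth}
\ord_u\Phi(u^it^jT)\geq i+aj+|T|-c
\qquad\text{for all }i\in\Z,\ j\geq0 .
\end{equation}

\medskip
\noindent\emph{The leading power.}
Let $\mathsf w$ multiply each monomial by its weight, and set
\[
\Theta:=\mathsf w+s_0+u^{-1}\bigl(P-(\epsilon-\tau_0)-(a-1)t\bigr)\star_t .
\]
By \eqref{eq:R2}, \eqref{eq:f} and $\lambda=-\tau_0$, we have $\Phi\circ\Theta=(u\partial_u+s)\circ\Phi$.

By \eqref{eq:weight}, the last summand of $\Theta$ raises weights by elements of $\Sigma$. The class $\epsilon-\tau_0$ involves only $T_i$ with $|T_i|\geq2$. So the weight-preserving part of this summand comes from the vertical terms of $P\star_t$. By the divisor equation, this part is $u^{-1}P\cup$, whose $(n+2)$nd power is zero.

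The pairing $g$ is nondegenerate on $H_{\Hdg}(X)$, and the $e_{0,T}$ span $\cH$. We can therefore choose a homogeneous $T$ with $\ord_u\Phi(T)=0$. Put
\[
p(z):=\prod_{\sigma\in\Sigma,\ \sigma\leq c}\bigl(z-s_0-|T|-\sigma\bigr)^{n+2}.
\]
Applying the factors in increasing order of $\sigma$, we see that $p(\Theta)T$ contains only monomials of weight greater than $c$. By \eqref{eq:growth}, the series
\[
p(u\partial_u+s)\Phi(T)=\Phi\bigl(p(\Theta)T\bigr)
\]
has no constant term. Thus $p(s)=0$, and $s\in s_0+\Sigma$.
\end{proof}

\end{document}
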